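\documentclass[oneside]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{conjecture}[equation]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\eps}{\varepsilon}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\inj}{\operatorname{inj}}
\newcommand{\cf}{\operatorname{cf}}
\newcommand{\tw}{\operatorname{tw}}
\newcommand{\Tr}{\operatorname{Tr}}

\begin{document}

\title[Triangulation complexity and twisting]{The triangulation complexity and twisting \\ of geometric 3-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

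\begin{abstract}
We determine the triangulation complexity of every closed orientable aspherical Seifert fibred space, up to a universal factor, in terms of its Seifert invariants. With work of Lackenby and Purcell, this settles the problem for seven of the eight geometries. For a closed hyperbolic 3-manifold, we compare the complexity with the volume plus the twisting of the short geodesics, which is defined by continued fractions. The two agree up to a universal constant times the square of the logarithm of the injectivity radius, and up to a universal constant under an arithmetic condition on the complex lengths. The lower bounds come from twisted signature defects, chosen so that their contributions from the thin parts do not cancel.
\end{abstract}

\maketitle

\section{Introduction}

A 3-manifold can be described combinatorially, by a triangulation, or geometrically, following Thurston. It is a basic problem to compare the two descriptions. The \emph{triangulation complexity} $\Delta(M)$ of a closed 3-manifold $M$ is the least number of tetrahedra from which $M$ can be built by pairing faces. Our goal is to compute $\Delta(M)$ from the geometry of $M$, up to a factor that does not depend on $M$. We write $A \asymp B$ when $A/B$ lies between two positive universal constants. All manifolds are oriented.

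Exact values of $\Delta$ are known for some infinite families; see \cite{JRT}, and \cite{HS} for a recent account. Up to a universal factor, Lackenby and Purcell \cite{LP2} determined $\Delta$ for elliptic and sol manifolds, and Jackson \cite{Jackson} did so for Seifert fibred spaces with non-empty boundary. To our knowledge, the case of closed Seifert fibred spaces has remained open. Efficient triangulations are known \cite{MP}, and the difficulty is the lower bound. For example, a Brieskorn sphere has no simplicial volume, no first homology and no essential surfaces.

Our first main result, proved in Section~\ref{sec:seifert}, settles this case. For a rational number $x$ with fractional part $[0;a_1,\dots,a_k]$, let $\cf(x) = a_1 + \dots + a_k$.

\begin{theorem}\label{thm:seifert}
Let $M$ be a closed aspherical Seifert fibred space. Suppose that its base, which need not be orientable, has genus $g$, that its Euler number is $e$, and that its singular fibres have invariants $q_1/p_1, \dots, q_n/p_n$. Then
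\[
\Delta(M) \asymp 1 + g + |e| + \sum_{i=1}^n \cf(q_i/p_i).
\]
\end{theorem}

Together with \cite{LP2}, this gives the order of $\Delta(M)$ for every closed geometric 3-manifold that is not hyperbolic.

For hyperbolic $M$, the volume is at most a constant times $\Delta(M)$ \cite{Thurston}. However, long Dehn fillings show that volume does not determine complexity. Lackenby and Purcell \cite{LP1} found the order of $\Delta$ for fibred manifolds, with constants depending on the genus of the fibre. We treat all closed hyperbolic manifolds, using two quantities computed from the complex length of a geodesic.

\begin{definition}\label{def:twisting}
Let $\gamma$ be a primitive closed geodesic with complex length $\ell + 2\pi i \alpha$, where $\alpha \in [0,1)$. We call $\gamma$ \emph{short} if $\ell < 10^{-6}$.
\begin{enumerate}
\item Write $\alpha = [0;a_1,a_2,\dots]$, and let $v_0 = 1, v_1, \dots$ be the denominators of the convergents. Set $v_{-1} = 0$, and let $J \geq 0$ be the largest index with $v_{J-1}v_J \leq 1/\ell$. The \emph{twisting} of $\gamma$ is $\tw(\gamma) = a_1 + \dots + a_J$.
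\item Put $z = \alpha + i\ell/2\pi$, and let $\lambda(w)$ be the length of a shortest non-zero vector of $\ZZ + \ZZ w$. The \emph{modulus} $m(\gamma)$ of a short geodesic is the least positive integer $m$ with $\lambda(mz) \geq 400\,\lambda(z)$.
\end{enumerate}
\end{definition}

We prove the following in Section~\ref{sec:hyperbolic}.

\begin{theorem}\label{thm:hyperbolic}
There is a constant $C$ such that, for any closed hyperbolic 3-manifold $M$ with set of unoriented short geodesics $\cS$,
\[
\frac1C \Big( \vol(M) + \sum_{\gamma \in \cS} \frac{\tw(\gamma)}{m(\gamma)^2} \Big) \leq \Delta(M) \leq C \Big( \vol(M) + \sum_{\gamma \in \cS} \tw(\gamma) \Big).
\]
\end{theorem}

The two bounds have the same order when the moduli are bounded. A large modulus is an arithmetic coincidence: for each $\ell$, the set of $\alpha$ with $m(\gamma) > m$ has measure at most $C/m$. Moreover, we always have $m(\gamma) \leq C\log(1/\ell)$. Both facts are proved in Lemma~\ref{lem:modulus}, and the second gives the following.

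\begin{corollary}
For any closed hyperbolic 3-manifold $M$, the ratio of $\vol(M) + \sum_{\gamma \in \cS} \tw(\gamma)$ to $\Delta(M)$ lies between $1/C$ and $C \log^2(2 + 1/\inj(M))$.
\end{corollary}

We have not been able to remove the factor $m(\gamma)^{-2}$, so the hyperbolic case is not completely settled. We discuss this in Section~\ref{sec:conjecture}.

\subsection{An application to Brieskorn spheres}

The quantity $\cf(q/p)$ is unchanged when $q$ is replaced by $\pm q^{\pm 1}$ modulo $p$. So Theorem~\ref{thm:seifert} takes a simple form for Brieskorn spheres.

\begin{corollary}
If $p, q, r \geq 2$ are pairwise coprime, then
\[
\Delta(\Sigma(p,q,r)) \asymp \cf(qr/p) + \cf(pr/q) + \cf(pq/r).
\]
\end{corollary}

\subsection{Rho invariants}

A \emph{trace} on a group is a positive definite, conjugation invariant function $\tau$ with $\tau(1) = 1$. Each trace $\tau$ on $\pi_1(M)$ determines a signature defect $\rho_\tau(M)$, which we recall in Section~\ref{sec:rho}. Both lower bounds rest on the following estimate.

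\begin{theorem}\label{thm:rho}
There is a constant $C$ such that $|\rho_\tau(M)| \leq C \Delta(M)$ for every closed 3-manifold $M$ and every trace $\tau$ on $\pi_1(M)$.
\end{theorem}

Cha \cite{Cha} proved this for traces that come from regular representations of groups, and introduced the use of such invariants to bound complexity. We need general traces, and we obtain them from the analytic argument of Cheeger and Gromov \cite{CG}.

\subsection{Methodology}

Our starting point is the work of Davies, Juh\'asz, Lackenby and Tomasev \cite{DJLT}. They triangulate the thick part of a knot complement efficiently. They then show that the signature is half the natural slope plus explicit corrections from the Margulis tubes, with an error bounded by the number of tetrahedra. We use this idea in the opposite direction. If a signature is bounded by the size of \emph{every} triangulation, and equals a sum over solid tori up to a controlled error, then that sum bounds the complexity from below.

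One signature is not enough, since the contribution of a solid torus is an alternating sum. We therefore vary the coefficients, and use Riesz products to find coefficients for which a fixed proportion of the terms have the same sign. This device comes from the proof of Sidon's theorem on lacunary series \cite{Zygmund}. The passage from Seifert fibred spaces to lens spaces is as in Fintushel--Stern \cite{FS}. The link between eta invariants of hyperbolic Dehn fillings and continued fractions is due to Meyerhoff and Neumann \cite{MN}. Throughout, $C$ and $c$ are positive universal constants that may change from line to line.

\section{Continued fractions and twisting}\label{sec:cf}

Let $\|x\|$ be the distance from $x$ to $\ZZ$. Let $\alpha = [0;a_1,a_2,\dots]$ have convergents $u_j/v_j$, starting with $(u_{-1},v_{-1}) = (1,0)$ and $(u_0,v_0) = (0,1)$. Put $d_j = |v_j\alpha - u_j|$. Whenever the terms are defined,
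\[
\frac{1}{2v_{j+1}} \leq d_j \leq \frac{1}{v_{j+1}}, \qquad v_{j+2} \geq 2v_j, \qquad d_{j+2} \leq \frac{d_j}{2}, \qquad a_1 + \dots + a_j \leq v_j.
\]
Fix an integer $m \geq 1$. An index $j \geq 0$ with $md_j > 1/4$ has $v_{j+1} < 4m$, so
\begin{equation}\label{eqn:initial}
\sum_{j \,:\, md_j > 1/4} a_{j+1} < 4m.
\end{equation}
For a non-zero integer $k$, set
\[
B(k) = \frac{1}{m|k| \, \|mk\alpha\|} \in (0,\infty].
\]

\begin{lemma}\label{lem:riesz}
Let $\cJ$ be a finite set of indices $j \geq 0$ with $0 < md_j \leq 1/4$, and let $\kappa \in (0,1]$. Let $\beta$ be an even real function on $\ZZ \setminus \{0\}$ such that $|\beta| \leq B$, and $|\beta(v_j)| \geq \kappa B(v_j)$ for $j \in \cJ$. Then there is an even trigonometric polynomial $R \geq 0$ on $\RR/\ZZ$, with $\widehat R(0) = 1$ and degree at most $\frac43 \max_{\cJ} v_j$, with the following property. The sum $E = \sum_{k \neq 0} |\widehat R(k)| B(k)$, taken over the support of $\widehat R$, is finite, and
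\[
\sum_{k \neq 0} \widehat R(k)\beta(k) \geq \frac{\kappa E}{3}, \qquad E \geq \frac{\kappa}{10m^2} \sum_{j \in \cJ} a_{j+1}.
\]
\end{lemma}

\begin{proof}
Keep only the indices in one residue class modulo $4$, chosen to carry at least a quarter of $\sum_{\cJ} a_{j+1}$. Let $f_1 < \dots < f_r$ be the corresponding denominators $v_j$, and $e_1 > \dots > e_r$ the corresponding numbers $md_j$. Then $f_{s+1} \geq 4f_s$ and $e_{s+1} \leq e_s/4$. Since $B(v_j) = 1/(m^2v_jd_j) \geq a_{j+1}/m^2$, we have
\[
A := \sum_s B(f_s) \geq \frac{1}{4m^2}\sum_{j \in \cJ} a_{j+1}.
\]
Let $t = \kappa/5$, let $\eps_s$ be the sign of $\beta(f_s)$, and put
\[
R(x) = \prod_{s=1}^r \big(1 + 2t\eps_s \cos 2\pi f_s x\big).
\]
Each frequency of $R$ is uniquely of the form $k = \sum \nu_s f_s$ with $\nu_s \in \{0,\pm1\}$, and $|\widehat R(k)| = t^{\sum |\nu_s|}$. The frequencies $\pm f_s$ contribute $2tA$ to $E$, and at least $2t\kappa A$ to $\sum \widehat R\beta$.

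Now suppose that the first and last non-zero digits of $k$ are $\nu_s$ and $\nu_{s+h}$, with $h \geq 1$. Then $|k| \geq \frac23 4^h f_s$. Also, $mk\alpha$ is congruent modulo $1$ to a number whose absolute value lies between $\frac23 e_s$ and $\frac43 e_s \leq \frac13$. Hence $B(k) \leq \frac94 4^{-h} B(f_s)$. For given $s$ and $h$, the sum of $|\widehat R(k)|$ over these frequencies is $4t^2(1+2t)^{h-1} \leq 4t^2 2^{h-1}$. So all such frequencies together contribute at most $\frac92 t^2 A$ to $E$. Therefore $2tA \leq E \leq 3tA$ and
\[
\sum_{k \neq 0} \widehat R(k)\beta(k) \geq 2t\kappa A - \tfrac92 t^2A \geq t\kappa A. \qedhere
\]
\end{proof}

For coprime $0 < q < p$, define a function on $\ZZ/p$ by
\[
F_{p,q}(k) = \frac1p \sum_{j=1}^{p-1} \cot\frac{\pi j}{p} \, \cot\frac{\pi jq}{p} \, \cos\frac{2\pi jk}{p}.
\]

\begin{lemma}\label{lem:lens}
We have $|F_{p,q}(k+1) - F_{p,q}(k)| \leq 2$ for all $k$, and
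\[
\max F_{p,q} - \min F_{p,q} \geq c\,\cf(q/p) - C.
\]
\end{lemma}

\begin{proof}
The difference $F_{p,q}(k+1) - F_{p,q}(k)$ equals
\[
-\frac1p \sum_{j=1}^{p-1} \cot\frac{\pi jq}{p} \Big( \sin\frac{2\pi j(k+1)}{p} + \sin\frac{2\pi jk}{p} \Big).
\]
By Eisenstein's formula, $-\frac1p\sum_j \cot(\pi j/p)\sin(2\pi ja/p)$ is $2a/p - 1$ for $0<a<p$, and it vanishes for $a = 0$. Substituting $j \mapsto jq^{-1}$ gives the first claim.

For the second, apply Lemma~\ref{lem:riesz} with $\alpha = q/p$ and $m = 1$. Let $\beta(k) = \frac1p \cot(\pi k/p)\cot(\pi kq/p)$ for $0 < |k| < p/2$, and $\beta(k) = 0$ otherwise. Let $\cJ$ consist of the indices with $0 < d_j \leq 1/4$ and $v_j \leq p/4$. We may take $\kappa = 1/16$, because $x\cot x \geq \pi/4$ on $(0,\pi/4]$.

There are at most four indices with $v_j > p/4$, and they have $a_{j+1} \leq 3$. With \eqref{eqn:initial}, this gives $\sum_{\cJ} a_{j+1} \geq \cf(q/p) - 16$. As $R$ has degree at most $p/3$, the numbers $R(k/p)/p$ form a probability measure on $\ZZ/p$. The mean of $F_{p,q}$ for this measure is $\sum \widehat R \beta$, whereas its mean for the uniform measure is zero. The claim follows.
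\end{proof}

\begin{lemma}\label{lem:modulus}
The modulus of a short geodesic exists and is at most $C\log(1/\ell)$. For fixed $\ell$ and $m$, the set of $\alpha \in [0,1)$ for which it exceeds $m$ has measure at most $C/m$.
\end{lemma}

\begin{proof}
The lattice $\ZZ + \ZZ z$ has covolume $y = \ell/2\pi$. So $\lambda(z) \leq \sqrt\ell$ and $400\lambda(z) < 1$. It has at most $801^2$ non-zero vectors $kz - l$ shorter than $400\lambda(z)$, and each has $0 < |k| < 1/y$. Any prime $m$ dividing none of these $k$ satisfies $\lambda(mz) \geq 400\lambda(z)$. By Chebyshev's estimate, there is such a prime below $C\log(1/\ell)$.

If the modulus exceeds $m$, then $\lambda(mz) < r := 400\sqrt\ell < 1$. So $\|km\alpha\| < r$ for some $1 \leq k < r/(my)$. The set of these $\alpha$ has measure at most $2r^2/(my) \leq C/m$.
\end{proof}

\section{Triangulations and bounded geometry}\label{sec:geometry}

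The key to Theorem~\ref{thm:rho} is to pass from a triangulation to a metric at linear cost. We include a proof for want of a reference. It uses a version of Kirkpatrick's hierarchy \cite{Kirkpatrick} in which the degrees stay bounded.

\begin{proposition}\label{prop:metric}
Every closed 3-manifold $M$ has a metric with volume at most $C\Delta(M)$, injectivity radius at least $1$, and universal bounds on the curvature and each of its covariant derivatives.
\end{proposition}

\begin{proof}
Let $D = 6000$. We first show how to simplify a simplicial 2-sphere with $k \geq 100$ vertices, all of degree at most $D$.

At least half of the vertices have degree at most $11$, so we can choose $k/24$ of these that are pairwise non-adjacent. Remove them one at a time. By planarity, some vertex on the boundary of each hole is not joined to a non-consecutive boundary vertex. Fill the hole by a fan from that vertex. The result is simplicial, and has degrees at most $9D$.

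Next, replace each vertex of degree $d > D/2$ by a path with $\lceil 4d/D \rceil \leq 6d/D$ vertices. Divide its edges among these in consecutive blocks of size at most $D/4$. All degrees are now at most $D/2$, and all faces have at most $108$ sides. Cone each non-triangular face from a new vertex. We obtain a simplicial sphere with degrees at most $D$. The paths have at most $36k/D$ edges in total, and each edge accounts for at most three new vertices. So the new sphere has at most $47k/48$ vertices.

Each of these two steps can be performed so that the triangulations before and after have a common subdivision, with boundedly many pieces in each triangle. Iterating, we get triangulations $S_0, S_1, \dots, S_N$ of the sphere with $O(k)$ triangles in total, where $S_N$ has fewer than $100$ vertices. Give $S^2 \times [i,i+1]$ the product cell structure from $S_i$. Subdivide $S^2 \times \{i+1\}$ by the common subdivision of $S_i$ and $S_{i+1}$, and cone off the last sphere. This extends $S_0$ to a regular cell structure on a ball with $O(k)$ cells, each incident to boundedly many others.

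Now take the second barycentric subdivision of a minimal triangulation of $M$, and pass to the dual cell complex. Triangulate each dual 2-cell by a zigzag of diagonals, so that each corner receives at most two. Every dual 3-cell is then bounded by a simplicial sphere with degrees at most $9$. These spheres have $O(\Delta(M))$ vertices in total. Fill them as above and subdivide barycentrically. This triangulates $M$ with $O(\Delta(M))$ tetrahedra and bounded vertex degrees.

Finally, build a metric on the associated handle structure in order of index. Each handle meets boundedly many earlier ones. Inductively, the pattern and metric near its attaching region come from a finite list. So its attaching map and metric can also be chosen from a finite list. The resulting metric has finitely many local models, and rescaling by a universal constant completes the proof.
\end{proof}

\section{The rho invariant}\label{sec:rho}

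Let $M$ be a closed Riemannian 3-manifold. A trace $\tau$ on $\pi_1(M)$ determines a finite von Neumann algebra, and a flat bundle of Hilbert modules of dimension one over it. Let $\square$ and $\square_0$ be the Laplacians on 1-forms and on functions with values in this bundle, and let $D = *d$ on 1-forms. Suppose that $P$ is one of $e^{-t\square}$, $e^{-t\square_0}$ and $De^{-t\square}$. Its von Neumann trace is
\begin{equation}\label{eqn:trace}
\Tr_\tau P = \sum_{g \in \pi_1(M)} \tau(g) \int_{\mathcal F} \operatorname{tr} k_P(x,gx)\,dx,
\end{equation}
where $k_P$ is the corresponding kernel on the universal cover and $\mathcal F$ is a fundamental domain. The sum converges absolutely, by the Gaussian bounds of \cite{CGT}. Let $\delta$ be the trace that vanishes away from the identity. Following \cite{CG,Lott}, we define
\[
\rho_\tau(M) = \frac{1}{\sqrt\pi}\int_0^\infty t^{-1/2}\,(\Tr_\tau - \Tr_\delta)(De^{-t\square})\,dt.
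\]
The integrand involves only the terms with $g \neq 1$, so it is exponentially small as $t \to 0$. Write $\rho^S_\tau$ for the same integral over $(0,S]$. For real $x \neq 0$, we have $\pi^{-1/2}\int_S^\infty t^{-1/2}|x|e^{-tx^2}dt \leq e^{-Sx^2}$. Also, $D$ vanishes on closed forms, and $\square$ on exact forms is equivalent to $\square_0$ off its kernel, which has dimension at most one. Hence
\begin{equation}\label{eqn:tail}
|\rho_\tau - \rho_\tau^S| \leq N_\tau(S) + N_\delta(S), \qquad N_\tau(S) := \Tr_\tau e^{-S\square} - \Tr_\tau e^{-S\square_0} + 1.
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:rho}]
We first recall why $\rho_\tau$ does not depend on the metric. The argument of \cite[Section 4]{CG} applies to any trace. Along a path of metrics, $\dot D = AD$, where $A = \dot{*}\,{*}$ is a bundle endomorphism. We have $\square = D^2 + dd^*$ and $Dd = 0$. So Duhamel's formula and the trace property show that the derivative of $\Tr_\tau(De^{-t\square})$ is $(1 + 2t\partial_t)\Tr_\tau(ADe^{-t\square})$. The derivative of $\rho^S_\tau$ is therefore
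\[
\frac{2}{\sqrt\pi}\,S^{1/2}\,(\Tr_\tau - \Tr_\delta)(ADe^{-S\square}),
\]
since the boundary term at $t = 0$ vanishes. Now
\[
|S^{1/2}\Tr_\tau(ADe^{-S\square})| \leq \|A\| \Tr_\tau\big(S^{1/2}|D|e^{-S\square}\big).
\]
This is uniformly bounded for $S \geq 1$, and tends to zero as $S \to \infty$ by dominated convergence. The same holds for $\delta$. Integrating along the path shows that $\rho_\tau$ is constant.

Now use the metric of Proposition~\ref{prop:metric}, and take $S = 1$. We have $|\tau| \leq 1$, and $d(x,gx) \geq 2$ for $g \neq 1$. The Gaussian bounds then give $|\Tr_\tau - \Tr_\delta|(De^{-t\square}) \leq Ce^{-c/t}\vol(M)$ for $t \leq 1$. They also give $N_\tau(1) + N_\delta(1) \leq C\vol(M)$. The theorem follows from \eqref{eqn:tail}.
\end{proof}

Suppose that $U$ is a unitary representation of finite rank, with normalised character $\tau$. Let $r(M,U) = \rho_\tau(M) - \rho_{\mathbf 1}(M)$, where $\mathbf 1$ is the constant trace. This is the Atiyah--Patodi--Singer invariant divided by the rank, and $|r(M,U)| \leq C\Delta(M)$. We use two facts from \cite[II, Section 2]{APS}.
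\begin{enumerate}
\item If $M = \partial W$ and $U$ extends over $W$, then $\pm r(M,U)$ is the signature of $W$ minus the $U$-twisted signature divided by the rank.
\item Let $L$ be the quotient of $S^3$ by $\zeta(z_1,z_2) = (e^{2\pi i/p}z_1, e^{2\pi iq/p}z_2)$, and let $\chi_k(\zeta) = e^{2\pi ik/p}$. Then $r(L,\chi_k) = \pm(F_{p,q}(k) - F_{p,q}(0))$, with a sign independent of $k$.
\end{enumerate}
Note that $\zeta$ is represented by the core of a Heegaard solid torus. Either core can be put in this position, at the cost of replacing $q$ by $\pm q^{\pm1}$.

\begin{lemma}\label{lem:refill}
Let $X$ be a compact 3-manifold bounded by a torus, and let $V$ and $V'$ be solid tori with the same boundary as $X$. Let $U$ be a unitary representation of $\pi_1(X)$ of finite rank that is trivial on both meridians. Then
\[
\big| r(X \cup V, U) - r(X \cup V', U) - r(V \cup -V', U) \big| \leq 2.
\]
\end{lemma}

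\begin{proof}
Take the product of $(X \cup V') \sqcup (V \cup -V')$ with an interval, and identify the two copies of $V'$ at the top. This is a cobordism to $X \cup V$ over which $U$ extends. It has one 1-handle and one 2-handle, so both normalised signatures have absolute value at most $1$.
\end{proof}

\section{Seifert fibred spaces}\label{sec:seifert}

\begin{proof}[Proof of Theorem~\ref{thm:seifert}]
Normalise so that $0 < q_i < p_i$, and put $\Sigma = \sum_i \cf(q_i/p_i) \geq n$. Remove the singular fibres and one regular fibre. We obtain a circle bundle with fibre $h$ and boundary sections $c_0, \dots, c_n$. The manifold $M$ is its filling along $c_0 + bh$ and the slopes $p_ic_i + q_ih$, where $|e + b| \leq n$.

The bundle has a triangulation with $O(1+g+n)$ tetrahedra in which each boundary torus has one vertex, and has $c_i$ and $h$ as edges. Attaching layered solid tori gives the known upper bound \cite{MP}
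\begin{equation}\label{eqn:upper}
\Delta(M) \leq C(1 + g + |b| + \Sigma).
\end{equation}
This does not use asphericity.

For the lower bound, we may assume that the base is orientable. Otherwise, pass to the double cover that orients it. This at most doubles $\Delta$, doubles $e$ and $\Sigma$, and replaces $g$ by $g-1$. Let $\Gamma = \pi_1(M)/\langle h \rangle$ be the orbifold group. As $M$ is aspherical, $h$ has infinite order and $\Gamma$ has an infinite surface subgroup of finite index $d$. Moreover, $g \geq 1$ or $n \geq 3$.

\emph{The base.} The group $\Gamma$ is generated by $\Delta(M)+1$ elements. So the surface subgroup has rank at most $d\Delta(M) + 1$. Its first Betti number is at least $d(2g - 2 + n/2)$. Hence $g + n \leq C\Delta(M)$.

\emph{The singular fibres.} Suppose that $n \geq 1$, and choose any integers $k_i \in [p_i/3, p_i/2]$. We claim that there is a representation $\Gamma \to SO(3)$ sending each $c_i$, for $i \geq 1$, to a rotation through $2\pi k_i/p_i$. If $g \geq 1$, this holds because every rotation is a commutator. Suppose that $g = 0$. Two rotations with given angles in $[2\pi/3,\pi]$ can be positioned so that their product has any given angle in that interval, by the spherical triangle inequalities. The claim follows by induction on $n \geq 3$.

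Let $U_s$ be the composition with the irreducible representation of $SO(3)$ of rank $2s+1$. It is trivial on $h$. So we may replace the filling slopes $p_ic_i + q_ih$ by $h$, one at a time, and apply Lemma~\ref{lem:refill}. The final manifold is a connected sum of $2g+n-1$ copies of $S^1 \times S^2$, which has complexity $O(g+n)$. The lens space $L_i$ that appears at the $i$th step has $c_i$ as a core. Its function in (2) above is $F_i = F_{p_i,q_i'}$, where $q_i' \equiv \pm q_i^{\pm1}$ modulo $p_i$. Theorem~\ref{thm:rho} now gives
\[
\Big| \sum_i r(L_i,U_s) \Big| \leq C(\Delta(M) + g + n) \leq C\Delta(M).
\]
The eigenvalues of $U_s(c_i)$ are $e^{2\pi \sqrt{-1}\, jk_i/p_i}$ for $|j| \leq s$. Multiply the sum for $s = 6$ by $13$, and subtract $11$ times the sum for $s = 5$. We obtain
\[
\Big| \sum_i \eps_i\big(F_i(6k_i) - F_i(0)\big) \Big| \leq C\Delta(M),
\]
where the signs $\eps_i$ do not depend on the $k_i$.

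As $k_i$ varies, $6k_i$ runs through the multiples of $6$ in $[2p_i,3p_i]$. These come within $6$ of every residue modulo $p_i$. By the first part of Lemma~\ref{lem:lens}, we can therefore bring every $\eps_iF_i(6k_i)$ within $12$ of the maximum of $\eps_i F_i$, or every one within $12$ of the minimum. Subtracting these two cases gives $\sum_i (\max F_i - \min F_i) \leq C\Delta(M)$. The second part of Lemma~\ref{lem:lens} then gives $\Sigma \leq C\Delta(M)$.

\emph{The Euler number.} The group $\pi_1(M)/\langle h^2 \rangle$ is a central extension of $\Gamma$ by $\ZZ/2$. It splits over any index two subgroup of the surface subgroup, because $H^2(\,\cdot\,;\ZZ/2)$ of a surface is killed by a double cover. So $h$ survives as a central involution in a finite quotient. Hence $\pi_1(M)$ has a unitary representation $U$ of finite rank with $U(h) = -I$.

Let $b' \in \{0,1\}$ have the same parity as $b$, and suppose that $p = |b - b'| > 0$. Let $M'$ be obtained by using $c_0 + b'h$ in place of $c_0 + bh$. Then $U$ is trivial on both slopes. In Lemma~\ref{lem:refill}, the lens space is $L(p,\pm1)$, and $U$ restricts to a multiple of its character of order two. Its invariant has absolute value
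\[
F_{p,1}(0) - F_{p,1}(p/2) = \frac2p\sum_{j \text{ odd}} \cot^2\frac{\pi j}{p} = \frac p2 - 1.
\]
So $|b| \leq C(\Delta(M) + \Delta(M'))$. By \eqref{eqn:upper} and the previous steps, $\Delta(M') \leq C(1+g+\Sigma) \leq C\Delta(M)$. Hence $|e| \leq C\Delta(M)$.
\end{proof}

\section{Proof of Theorem~\ref{thm:hyperbolic}}\label{sec:hyperbolic}

Let $M$ be closed and hyperbolic, and let $\eps = 0.1$, which is less than the Margulis constant \cite{Meyerhoff}. The points that lie on an essential loop shorter than $\eps$ form a disjoint union of round tubes. Orient each $\gamma \in \cS$, and let $V_\gamma$ be the tube around it. Write $R_\gamma$ for its radius and $A_\gamma$ for the area of its boundary. We use the notation of Definition~\ref{def:twisting}.

The first homology of the torus at distance $r$ from $\gamma$ is naturally $\ZZ + \ZZ z$. Here $1$ is the meridian, and $kz - l$ is homotopic in $V_\gamma$ to $\gamma^k$. The Euclidean length of the class $w$ lies between $2\pi|w|\sinh r$ and $2\pi|w|\cosh r$. As $\lambda(z) \leq \sqrt\ell < 10^{-3}$, a shortest vector is not a meridian. So
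\begin{equation}\label{eqn:radius}
2\pi\lambda(z)\cosh R_\gamma \geq \eps,
\end{equation}
and in particular $R_\gamma > 2$. Every essential curve on $\partial V_\gamma$ has length at least $\eps$. Thus $A_\gamma = 2\pi\ell\sinh R_\gamma\cosh R_\gamma$ is bounded below, and it is at most $3\vol(V_\gamma)$. Therefore
\begin{equation}\label{eqn:areas}
|\cS| \leq C\sum_{\gamma \in \cS} A_\gamma \leq C\vol(M).
\end{equation}
Let $X$ be the complement of these tubes. The injectivity radius of $M$ is bounded below on $X$, and the tubes are a definite distance apart.

\begin{proof}[Proof of the upper bound]
Apply the construction of J{\o}rgensen and Thurston to $X$; see \cite[Section 5.11]{Thurston}, \cite{KR} and \cite[Sections 3 and 6]{DJLT}. It gives a triangulation with at most $C\vol(M)$ tetrahedra. The boundary triangles have diameter less than $\eps/100$, and boundedly many of them meet any ball of radius $\eps$. So an essential loop of length $L$ in $\partial X$ is homotopic in $\partial X$ to one crossing at most $CL$ edges.

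Fix $\gamma \in \cS$, and let $w_j = v_jz - u_j$. Then $w_{-1}$ is the meridian, and $w_{J-1}$ and $w_J$ form a basis of the lattice. By the definition of $J$, we have $v_{J-1}\ell \leq 1/v_J$ and $d_J \leq v_J\ell$. Hence $|w_{J-1}| \leq 2/v_J$ and $|w_J| \leq 2v_J\ell$. So the lengths of these two slopes on $\partial V_\gamma$ have product at most $16\pi^2\ell\cosh^2R_\gamma \leq CA_\gamma$. Each length is at least $\eps$, so each is at most $CA_\gamma$. After removing monogons and bigons, we may represent the slopes by simple closed curves that meet once and cross at most $CA_\gamma$ edges.

We have $w_{j+1} = a_{j+1}w_j + w_{j-1}$. So there is a layered solid torus with meridian $w_{-1}$ and at most $\tw(\gamma) + C$ tetrahedra that has $w_{J-1}$ and $w_J$ as boundary edges. Join it to $X$ by a collar. The two curves, multiplied by an interval, cut this collar into a ball. We obtain a cell structure on $M$. Coning off its 2-cells and then its 3-cells gives a triangulation with at most $C(\vol(M) + \sum_\gamma (A_\gamma + \tw(\gamma)))$ tetrahedra. Now apply \eqref{eqn:areas}.
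\end{proof}

For the lower bound, we need traces whose values on the different short geodesics can be prescribed independently. These come from the next lemma. It is a weak form of the Cohen--Lyndon property of group theoretic Dehn fillings \cite{Sun}, with constants that do not depend on the group. The proof adapts the area argument of Agol \cite{Agol} and Lackenby \cite{Lackenby}.

\begin{lemma}\label{lem:relations}
Suppose that $g_1 \cdots g_n = 1$ in $\pi_1(M)$, where $g_a$ is conjugate to $\gamma_a^{k_a}$ and $\gamma_a \in \cS$. Suppose that $m(\gamma_a)$ divides $k_a$ for all but at most one $a$. Then $\sum_{a : \gamma_a = \gamma} k_a = 0$ for every $\gamma \in \cS$.
\end{lemma}

\begin{proof}
Take a counterexample with $n$ minimal. No $k_a$ is zero. The non-trivial powers of the elements of $\cS$ are pairwise non-conjugate, so $n \geq 3$. There is a map $f$ from the $n$-holed sphere $P$ to $M$ that sends the $a$th boundary component to $\gamma_a$ with degree $k_a$. Triangulate $P$ with one vertex on each boundary component, and straighten $f$. There are $3n-4$ triangles, so $f$ has area less than $10(n-1)$.

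We claim that no essential arc of $P$ is mapped into a tube $V_\gamma$. Otherwise, homotope $f$ so that the arc maps into $\gamma$, and cut along it. If the arc joins different boundary components, we get a counterexample with $n-1$ components. If not, we get two planar surfaces, each with fewer than $n$ boundary components. The degree $k_a$ of the component that was cut splits as $k' + k''$. In one piece, say the one with degree $k'$, all the uncut components have divisible degrees. By minimality, the conclusion holds for this piece, so $m(\gamma)$ divides $k'$. The other piece then also satisfies the hypothesis, and hence the conclusion. Adding the two conclusions gives a contradiction, which proves the claim.

For $u \in (0,1)$, let $V_\gamma(u)$ be the closed tube of radius $R_\gamma - u$. For almost all $u$, the map $f$ is transverse to every $\partial V_\gamma(u)$. Consider an index $a$ with $m(\gamma_a) \mid k_a$. Let $P_a$ be the component of $f^{-1}(V_{\gamma_a}(u))$ that contains the $a$th boundary component. By the claim, $P_a$ contains no other component of $\partial P$, and the other components all lie beyond a single curve of $\partial P_a$. This curve is parallel to the $a$th boundary component. So its image is a loop on $\partial V_{\gamma_a}(u)$ that is homotopic to $\gamma_a^{k_a}$. Its class is therefore a non-zero vector of $\ZZ + \ZZ\, m(\gamma_a)z$. By \eqref{eqn:radius}, its length is at least
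\[
2\pi\sinh(R_{\gamma_a} - 1) \cdot 400\lambda(z) \geq 400\,\eps\,\frac{\sinh(R_{\gamma_a}-1)}{\cosh R_{\gamma_a}} \geq 10.
\]
There are at least $n-1$ such curves, and they are distinct. By the coarea formula, $f$ has area at least $10(n-1)$, which is a contradiction.
\end{proof}

\begin{corollary}\label{cor:trace}
Suppose that we are given a probability density $Q_\gamma$ on $\RR/\ZZ$ for each $\gamma \in \cS$. Then there is a trace $\tau$ on $\pi_1(M)$ such that $\tau(\gamma^{m(\gamma)k}) = \widehat Q_\gamma(k)$ for all $k$, and $\tau(\gamma^k) = 0$ when $m(\gamma) \nmid k$.
\end{corollary}

\begin{proof}
Let $N$ be the normal closure of the elements $\gamma^{m(\gamma)}$. By Lemma~\ref{lem:relations}, the exponent sum in the conjugates of $\gamma^{m(\gamma)}$ is a well-defined homomorphism $\phi_\gamma \colon N \to \ZZ$. It is invariant under conjugation by $\pi_1(M)$. The lemma also shows that $\gamma^k \in N$ only if $m(\gamma) \mid k$. Set $\tau(g) = \prod_\gamma \widehat Q_\gamma(\phi_\gamma(g))$ for $g \in N$, and $\tau(g) = 0$ otherwise. On $N$, this is an average of homomorphisms to the circle, so it is positive definite. Extension by zero preserves this property.
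\end{proof}

We evaluate $\rho_\tau$ in the hyperbolic metric, using the trace formulas of Millson \cite{Millson} and Fried \cite{Fried}; see also \cite{LL}. They are proved by evaluating \eqref{eqn:trace} one conjugacy class at a time, so they remain valid with the weights $\tau(g)$. Write $\ell_g + i\theta_g$ for the complex length of $g \neq 1$, and $\ell_g^0$ for the length of its primitive root. For $S \geq 1$, they state that
\begin{align}
\rho^S_\tau &= \pm\frac1\pi \sum_{[g] \neq 1} \tau(g)\,\frac{\ell^0_g}{\ell_g}\,\frac{\sin\theta_g}{\cosh\ell_g - \cos\theta_g}\,e^{-\ell_g^2/4S}, \label{eqn:odd}\\
N_\tau(S) &= 1 + \frac{(2+4S)\vol(M)}{(4\pi S)^{3/2}} + \frac{1}{\sqrt{4\pi S}}\sum_{[g] \neq 1} \tau(g)\,\frac{\ell^0_g\cos\theta_g}{\cosh\ell_g - \cos\theta_g}\,e^{-\ell_g^2/4S}. \label{eqn:even}
\end{align}
The sign depends only on orientation conventions.

\begin{proof}[Proof of the lower bound]
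Fix $S = 10^4$. We first bound the terms of \eqref{eqn:odd} and \eqref{eqn:even} that do not come from powers of short geodesics. The corresponding geodesics meet $X$ and have length at least $10^{-6}$. A maximal $10^{-7}$-separated subset of $X$ has at most $C\vol(M)$ points. At each of them, there are at most $Ce^{2L}$ homotopy classes of loops of length at most $L+1$. So at most $Ce^{2L}\vol(M)$ of these conjugacy classes have length at most $L$. Their total contribution to each formula is therefore at most $C\vol(M)$, for any trace.

Now fix $\gamma \in \cS$, and write $m = m(\gamma)$. With the sign from \eqref{eqn:odd}, put
\[
\beta_\gamma(k) = \pm\frac{1}{m|k|}\,\frac{\sin(2\pi m|k|\alpha)}{\cosh(mk\ell) - \cos(2\pi mk\alpha)}\,e^{-(mk\ell)^2/4S}.
\]
Define $B$ as in Section~\ref{sec:cf}. For real $u \neq 0$ and $x$, we have
\[
\frac{|\sin 2\pi x|}{\cosh u - \cos 2\pi x} \leq |\cot \pi x| \leq \frac{1}{\|x\|}, \qquad \cosh u - \cos 2\pi x \geq 4|u|\,\|x\|.
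\]
The second inequality holds because the left side is $2\sinh^2(u/2) + 2\sin^2\pi x$. Hence
\begin{equation}\label{eqn:majorant}
|\beta_\gamma(k)| \leq B(k), \qquad \frac{\ell}{\cosh(mk\ell) - \cos(2\pi mk\alpha)} \leq B(k).
\end{equation}

Let $\cJ$ consist of the indices $0 \leq j < J$ with $md_j \leq 1/4$. For such $j$, put $x = md_j$ and $u = mv_j\ell$. Since $v_jv_{j+1} \leq 1/\ell$, we have $u \leq m/v_{j+1} \leq 2x \leq 1/2$. So $\sin 2\pi x \geq 4x$ and $\cosh u - \cos 2\pi x \leq 22x^2$. It follows that $|\beta_\gamma(v_j)| \geq B(v_j)/8$. We may therefore apply Lemma~\ref{lem:riesz} with $\kappa = 1/8$. Using \eqref{eqn:initial}, we obtain a density $Q_\gamma$ and a number $E_\gamma$ such that
\[
\sum_{k \neq 0}\widehat Q_\gamma(k)\beta_\gamma(k) \geq \frac{E_\gamma}{24}, \qquad E_\gamma = \sum_{k \neq 0} |\widehat Q_\gamma(k)|B(k) \geq \frac{\tw(\gamma) - 4m}{80m^2}.
\]

Let $\tau$ be the trace given by Corollary~\ref{cor:trace}. By \eqref{eqn:odd}, \eqref{eqn:even} and \eqref{eqn:majorant},
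\[
\rho_\tau^S \geq \frac{1}{24\pi}\sum_{\gamma} E_\gamma - C\vol(M), \qquad N_\tau(S) + N_\delta(S) \leq \frac{1}{\sqrt{4\pi S}}\sum_\gamma E_\gamma + C\vol(M).
\]
Here we have absorbed constants into $\vol(M)$, which is bounded below. As $S = 10^4$, inequality \eqref{eqn:tail} gives $\rho_\tau(M) \geq \frac{1}{100}\sum_\gamma E_\gamma - C\vol(M)$. By \eqref{eqn:areas} and Theorem~\ref{thm:rho},
\[
\sum_{\gamma \in \cS} \frac{\tw(\gamma)}{m(\gamma)^2} \leq C\rho_\tau(M) + C\vol(M) \leq C\Delta(M) + C\vol(M).
\]
The result follows, since $\vol(M) \leq C\Delta(M)$.
\end{proof}

\section{A conjecture about hyperbolic manifolds}\label{sec:conjecture}

The modulus enters only through Lemma~\ref{lem:relations}. If a short slope on $\partial V_\gamma$ is a power of $\gamma^m$, then killing $\gamma^m$ also performs a short Dehn filling, and the group may collapse. The exponent of such a slope can be divisible by every small integer, so no single choice of $m$ works for all geodesics. For Seifert fibred spaces, representations to $SO(3)$ let us avoid this difficulty. We expect that it is a feature of the method and not of the manifolds.

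\begin{conjecture}
For closed hyperbolic 3-manifolds,
\[
\Delta(M) \asymp \vol(M) + \sum_{\gamma \in \cS}\tw(\gamma).
\]
\end{conjecture}

\end{document}
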